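\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Uniqueness for the vortex-wave system]{Weighted estimates near a point vortex and uniqueness for the vortex-wave system with bounded vorticity}
\author{Claude}
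\date{Autonomous unpublished manuscript}

\begin{abstract}
The vortex-wave system describes a planar ideal fluid whose vorticity is the sum of a function and finitely many point vortices. We prove that its solution is unique, as long as the vortices do not collide, for every initial vorticity in $L^1\cap L^\infty$. Earlier results require the vorticity to be constant near each vortex. The proof combines weighted estimates in logarithmic polar coordinates with a cancellation in time caused by the differential rotation around a vortex. We also show that a particle starting at a small distance $r$ from a vortex stays at distance $r+O(r^3\log^2r)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider an ideal incompressible fluid in $\R^2$ whose vorticity consists of a bounded function $\om(t,x)$ and of $N$ point vortices with positions $z_j(t)$ and circulations $\gamma_j\neq0$. Writing $B(x)=x^\perp/(2\pi|x|^2)$, the motion is governed by the vortex-wave system
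\[
\mbox{(VW)}\quad\left\{\begin{array}{l}
\partial_t\om+u\cdot\nabla\om=0,\qquad u=B*\om+\sum_k\gamma_kB(\cdot-z_k),\\[2pt]
\dot z_j=(B*\om)(t,z_j)+\sum_{k\ne j}\gamma_kB(z_j-z_k).
\end{array}\right.
\]
The initial data are $\om_0\in L^1\cap L^\infty(\R^2)$ and distinct points $z_j(0)$. A \emph{Lagrangian solution} consists of $C^1$ curves $z_j$, distinct at each time and solving the second line, and of area-preserving homeomorphisms
\[
X(t,\cdot):\R^2\setminus\{z_j(0)\}_j\to\R^2\setminus\{z_j(t)\}_j
\]
such that $\partial_tX=u(t,X)$, $X(0,a)=a$ and $\om(t,X(t,a))=\om_0(a)$.

\medskip
Let us recall what is known. Without point vortices, uniqueness is Yudovich's theorem \cite{Yu}. Recent preprints \cite{Choi,Coi} show that it fails if $L^\infty$ is replaced by the intersection of all $L^p$, $p<\infty$; see also \cite{HQSZ}. Bounded vorticity is therefore the natural class for (VW).

The system was introduced by Marchioro and Pulvirenti \cite{MP}. They constructed Lagrangian solutions, which are global when the $\gamma_j$ have the same sign. Uniqueness was proved by Starovoitov \cite{St} for Lipschitz $\om_0$ which is constant near the vortex, and by Lacave and Miot \cite{LM} for bounded $\om_0$ which is constant near the vortex. The transport equation with a given velocity of the above form is studied in \cite{LM,CLMN}. Ionescu and Jia \cite{IJ} proved asymptotic stability of a point vortex under Gevrey perturbations supported away from it. To our knowledge, uniqueness without the constancy assumption has remained open, even for $N=1$ and $\om_0\in C_c^\infty$. A similar assumption appears for the Euler equations in domains with obtuse corners; see \cite{LZ} and the discussion in \cite{AN}.

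The difficulty is that the velocity gradient at distance $r$ from a vortex has size $r^{-2}$, whereas Yudovich's argument tolerates only about $\log(1/r)$. The constancy assumption makes this region invisible. Our main theorem removes the assumption.

\begin{theorem}[Uniqueness]\label{main}
Let $\om_0\in L^1\cap L^\infty(\R^2)$, let $z_1(0),\dots,z_N(0)$ be distinct, and let $\gamma_1,\dots,\gamma_N$ be nonzero. Any two Lagrangian solutions of \mbox{\rm(VW)} on $[0,T)$ with these data coincide. In particular, if the $\gamma_j$ have the same sign, there is exactly one global solution.
\end{theorem}

\begin{remark}
No continuity, sign or support condition is imposed on $\om_0$. The theorem also holds for distributional solutions; see Section 5.
\end{remark}

The classical estimate of \cite{MP} allows a particle at initial distance $r$ from a vortex to reach any distance between $r^{\exp(Ct)}$ and $r^{\exp(-Ct)}$. We prove that the distance is in fact almost conserved.

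\begin{theorem}[Distance to a vortex]\label{distance}
Consider a Lagrangian solution on $[0,T)$ and let $T'<T$. There is a constant $C$ such that, whenever $r=|a-z_j(0)|>0$ is small enough,
\[
\Big|\frac1{|X(t,a)-z_j(t)|^2}-\frac1{r^2}\Big|\le C\log^2\frac1r,\qquad0\le t\le T'.
\]
\end{theorem}

The spatial part of the proof follows the scheme used by Ming \cite{Ming} for elliptic problems on corner domains, which goes back to Kondrat'ev \cite{Kon}. One passes to the variables $(\log r,\theta)$, chooses a power weight in a gap between the exponents of the singular point, proves estimates on unit pieces of the resulting strip with uniform constants, and sums them. Here the singular point is the vortex and the exponents are the integers. The gap that we use lies between $1$ and $2$.

The main work is to obtain uniform constants, since the piece at distance $r$ carries a shear of strength $K=r^{-2}$. A radial displacement produces an angular velocity $K$ times larger, so a factor $1/K$ must be gained in the radial velocity. We gain it by integrating in time along pairs of particles. When two particles pass each other, the Biot--Savart kernel between them is close to a multiple of $1/(t-p)$. The angular velocity is monotone in $r$, so \emph{all the poles $p$ lie on the same side of the real axis}. Products of two such kernels therefore cancel in time. Only one logarithm is lost, and this is what Yudovich's limiting argument allows.

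Integrating a singular force in time along pairs of trajectories is an idea of Pfaffelmoser \cite{Pf} and Schaeffer \cite{Sch} for the Vlasov--Poisson system. Comparing two solutions through an integral distance between their flows is also classical \cite{MPbook,Lo}.

\subsection{Organization of the paper}
Section 2 introduces the coordinates, the weight and some norms in time. Section 3 contains the estimates for one solution and proves Theorem \ref{distance}. Section 4 compares two solutions and proves Theorem \ref{main}. Section 5 treats distributional solutions.

\subsection{Notations}\

\noindent - We identify $\R^2$ with $\C$. Particles are labelled by their initial positions $a,b,c$, and $X_a=X(\cdot,a)$;\\
\noindent - The points $z_j(0)$ also serve as labels, with $X_{z_j(0)}=z_j$, and $m=\om_0\,da+\sum_j\gamma_j\delta_{z_j(0)}$;\\
\noindent - A time interval $I$ has length $\tau$ and centre $t_I$. The concentric interval of length $n\tau$ is $nI$, and $I^*=3I$;\\
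\noindent - $f_I$ is the mean of $f$ on $I$, and $\av f_I=(\tau^{-1}\int_I|f|^2)^{1/2}$;\\
\noindent - $M$ is the uncentred Hardy--Littlewood maximal operator on $\R$;\\
\noindent - Constants in $\ls$, $\approx$ and $O(\cdot)$ may depend on the solutions and on a fixed compact time interval. They never depend on labels or on the parameters $K,L,\Lam,\tau$ below.

\section{Weighted spaces around a point vortex}

\subsection{Logarithmic coordinates}
Fix a Lagrangian solution on a compact interval $\cT$. Choose $r_0\le1/100$ such that the vortices stay at mutual distance at least $100r_0$. We use the classical fact that $B*\om$ is bounded and log-Lipschitz, with constants controlled by $\|\om\|_{L^1\cap L^\infty}$ \cite{MPbook}.

Fix one vortex $z_j$. In all local computations we take $\gamma_j=2\pi$. The general case follows by a reflection and a linear change of time, which only affect constants. For every label $a\neq z_j(0)$ set
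\[
Z_a=X_a-z_j=e^{\lam_a},\qquad \lam_a=y_a+i\theta_a,\qquad w_a=|Z_a|^{-2},
\]
where $\theta_a$ is continuous in time. Integrals in $c$ will omit the label $z_j(0)$. A fluid particle satisfies $\dot Z_a=iw_aZ_a+V(t,Z_a)$, where
\[
\overline{V(t,z)}=\frac1{2\pi i}\int\Big(\frac1{z-Z_c}+\frac1{Z_c}\Big)dm(c).
\]
Putting $\Psi(t,\lam)=z\overline{V(t,z)}$ for $z=e^\lam$, we have
\begin{equation}\label{Psi}
\Psi(t,\lam)=\frac1{2\pi i}\int k(\lam-\lam_c)\,dm(c),\qquad k(\zeta)=\frac{e^{2\zeta}}{e^\zeta-1}.
\end{equation}
With $\Psi_a=\Psi(t,\lam_a)$, the equations of motion become
\begin{equation}\label{motion}
\dot\lam_a=iw_a+w_a\overline{\Psi_a},\qquad \frac d{dt}|Z_a|^2=2\Re\Psi_a.
\end{equation}

The field $V$ is log-Lipschitz on $|z|\le10r_0$ and vanishes at $0$. In this disc, with $y=\Re\lam$ and $|\Re(\lam-\lam')|\le20$, it follows that
\begin{equation}\label{loglip}
|\Psi(\lam)|\ls e^{2y}|y|,\qquad
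|\Psi(\lam)-\Psi(\lam')|\ls e^{2y}|\lam-\lam'|\Big(|y|+\log^+\frac1{|\lam-\lam'|}\Big).
\end{equation}
For every label $c\ne z_j(0)$ we thus have
\begin{equation}\label{ell}
|\dot\lam_c-iw_c|\ls\ell_c,\qquad|\dot w_c|\ls\ell_cw_c.
\end{equation}
Here $\ell_c=|y_c|$ if $|Z_c|\le10r_0$. For the remaining fluid particles $\ell_c=1+\sum_{k\neq j}|X_c-z_k|^{-1}$, and for the other vortices $\ell_c=1$. In particular $|\dot y_c|\ls|y_c|$ near the vortex, so no particle reaches it.

These bounds also underlie the existence theorem of \cite{MP}. They are uniform when $B$ is smoothed radially, and the Arzel\`a--Ascoli theorem then gives a Lagrangian solution for a short time, whatever the signs of the $\gamma_j$. Since (VW) is reversible, we may extend every solution to small negative times. Two solutions with the same data will be given the same extension.

\subsection{The kernel and the weight}
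The kernel has the expansions
\begin{equation}\label{laurent}
k(\zeta)=-\sum_{n\ge2}e^{n\zeta}\quad(\Re\zeta<0),\qquad k(\zeta)=\sum_{n\le1}e^{n\zeta}\quad(\Re\zeta>0).
\end{equation}
Moreover $k(\zeta)=e^\zeta+\frac12+\frac12\coth\frac\zeta2$, so partial fractions give
\begin{equation}\label{partial}
k(\zeta_1)-k(\zeta_2)=e^{\zeta_1}-e^{\zeta_2}-\sum_{n\in\Z}\frac{\zeta_1-\zeta_2}{(\zeta_1+2\pi in)(\zeta_2+2\pi in)}.
\end{equation}
The gap between the exponents $1$ and $2$ in \eqref{laurent} decides the weight through the following lemma.

\begin{lemma}\label{weight}
For $0<\beta<1$, the integral operator with kernel $\big(|c|\max(|a|,|c|)\big)^{-1}$, taken with respect to $dc$, is bounded on $L^2(\R^2,|a|^{2\beta-2}da)$.
\end{lemma}
\begin{proof}
For $a=e^{y+i\theta}$ the norm is $\|e^{\beta y}f\|_{L^2(dy\,d\theta)}$. On $e^{\beta y}f$ the operator acts by integration in $\theta$ and convolution in $y$ with $e^{(\beta-2)y}\min(e^{2y},e^y)$. This function is integrable for $0<\beta<1$.
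\end{proof}

We shall take $\beta=1/2$, which gives the measure $|a|^{-1}da$.

\subsection{Some preliminaries}
For $g\in H^1(I)$ let
\[
\|g\|_I=\av g_I+\tau\av{\dot g}_I.
\]
This norm controls $\sup_I|g|$, and $\|gh\|_I\ls\|g\|_I\|h\|_I$. For a function $q$ with primitive $f$ let
\[
[q]_I=\av{f-f_I}_I.
\]
Integration by parts shows that
\begin{equation}\label{dual}
[q]_I\approx\sup\Big\{\Big|\int_Igq\,dt\Big|:\ g\in H^1_0(I),\ \|g\|_I\le1\Big\}\ls\int_I|q|\,dt.
\end{equation}

\begin{lemma}\label{bmo}
(i) If $[q]_J\le\Lam$ for all intervals $J\subset I$ of length at most $\tau/n$, then $[q]_J\le C_n\Lam$ for all $J\subset I$.

(ii) If $[q]_J\le\Lam$ for all $J\subset I$ and $|q|\ls K\Lam$, then $|f(t)-f(t')|\ls\Lam\log(2+K|t-t'|)$ on $I$.
\end{lemma}
\begin{proof}
Suppose two admissible intervals have lengths comparable to that of their intersection. Then the means of $f$ on them differ by $O(\Lam)$. For (i), cover $J$ by a chain of $O(n)$ such intervals. For (ii), halve $[t,t']$ repeatedly towards each endpoint until the length is below $1/K$, and then use the bound on $q$.
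\end{proof}

The next lemma treats interactions in which the singularity of $k$ plays no role. We always write $\zeta=\eta+i\xi$.

\begin{lemma}\label{phase}
Let $\zeta$ be a $C^1$ path on $I$ and let $g\in H^1_0(I)$.

(i) Suppose that $|\eta|\ge1$, $|\dot\zeta-i\Omega|\ls\ell$ and $|\dot\Omega|\ls\ell|\Omega|$, for real functions $\Omega\ne0$ and $\ell$. Then
\[
\Big|\int_Ig\,k'(\zeta)\,dt\Big|+\Big|\int_Ig\,\Im k(\zeta)\,dt\Big|\ls\int_I(|\dot g|+\ell|g|)\frac{\min(e^{2\eta},e^\eta)}{|\Omega|}\,dt.
\]

(ii) Let $\kappa$ be a fixed smooth function which is $2\pi$-periodic with zero mean in $\xi$. Suppose that $|\eta|\le20$ and $\int_I|\dot\zeta-i\Omega|\,dt\ls1$ for a real constant $\Omega$. Then
\[
\Big|\int_Ig\,\kappa(\zeta)\,dt\Big|\ls\|g\|_I\min(\tau,|\Omega|^{-1}).
\]
\end{lemma}
\begin{proof}
For holomorphic $F$ we have $F'(\zeta)=(i\Omega)^{-1}\frac d{dt}F(\zeta)+O(\ell|F'(\zeta)|/|\Omega|)$. Integrate by parts, first with $F=k$, and then with $F$ the termwise primitive of \eqref{laurent} without its constant term. That term is real and does not affect $\Im k$. This proves (i).

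For (ii), write $\kappa=\partial_\xi F$ with $F$ periodic. Then $\Omega\kappa(\zeta)=\frac d{dt}F(\zeta)+O(|\dot\zeta-i\Omega|)$, and we integrate by parts again.
\end{proof}

\section{Estimates for one solution near a vortex}

The aim of this section is the following proposition. By \eqref{loglip}, both functions estimated in it have pointwise size $O(KL)$.

\begin{proposition}\label{apriori}
There are $c_1,C_1>0$ with the following property. Let $L\ge10$, $5I\subset\cT$ and $\tau L\le c_1$. Let $e^{-L}\le|Z_a(t_I)|\le2r_0$ and $K=w_a(t_I)$. Then
\begin{equation}\label{ap1}
[\dot w_a]_I\le C_1L.
\end{equation}
If moreover $\zeta=\lam_a-\lam_b+2\pi in$ satisfies $|\eta|\le1$ and $|\zeta|\ge e^{-L}$ on $I$, then
\begin{equation}\label{ap2}
\big[K^2(\Psi_a-\Psi_b)/\zeta\big]_I\le C_1L.
\end{equation}
\end{proposition}

The proof is an induction on $K\tau$. We first derive consequences of such bounds with a larger constant.

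\subsection{The relative motion of two particles}\label{setting}
In this subsection and the next, $I^*\subset\cT$ and
\[
10\le L\le\Lam,\qquad\Lam\tau\le\eps_0,\qquad\tau^{-1}\le K\le e^{3L},
\]
where $\eps_0$ is a sufficiently small constant. Consider the set of labels
\[
\cA=\cA(K)=\{c:\ |y_c(t_I)+\tfrac12\log K|\le8\}.
\]
By \eqref{ell}, $y_c$ varies by less than $1/100$ on $I^*$ for $c\in\cA$. Hence $w_c\approx K$ and $|Z_c|\le r_0$ there. At each time, area preservation gives $dc\approx K^{-1}dy_c\,d\theta_c$.

A \emph{branch} of a pair $b,c\in\cA$ is one of the functions $\zeta=\lam_b-\lam_c+2\pi in$. The pair is \emph{regular} if all its branches satisfy $|\zeta|\ge e^{-7L}$ on $I^*$, and \emph{exceptional} otherwise.

Exceptional pairs are negligible. Indeed $|\dot\zeta|\ls K(|\zeta|+e^{-7L})$, so an exceptional pair has $|\zeta|\ls e^{-7L}$ during a time $1/K$. By Fubini's theorem, for fixed $b$ the exceptional labels $c$ have area $O(e^{-14L})$. On the annulus occupied by $\cA$ we have $|k(\lam-\lam_c)|\ls K^{-1/2}|e^\lam-Z_c|^{-1}$. Hence, for $\lam$ in this annulus,
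\begin{equation}\label{exc}
K^2\int_E|k(\lam-\lam_c)|\,dc\ls K^{3/2}|E|^{1/2}\ls e^{-2L}\qquad\text{if }E\subset\cA,\ |E|\ls e^{-14L}.
\end{equation}

For a branch of a regular pair put $q=K^2(\Psi_b-\Psi_c)/\zeta$. By \eqref{motion} and \eqref{loglip},
\begin{equation}\label{crude}
|q|\ls KL,\qquad|\dot\eta|\ls L|\zeta|,\qquad|\dot\zeta|\ls K|\zeta|.
\end{equation}
Call the pair \emph{close} if $|\eta(t_I)|\le1/2$. We assume that for every interval $J\subset I^*$,
\[
\mbox{(H)}\quad\left\{\begin{array}{ll}
[\dot w_c]_J\le\Lam&\text{for all }c\in\cA,\\[2pt]
[q]_J\le\Lam&\text{for all branches of close regular pairs in }\cA.
\end{array}\right.
\]

A branch \emph{crosses} if $\xi$ vanishes somewhere on $I^*$. In that case let $t_*$ be the first zero, and define
\[
v=w_b(t_*)-w_c(t_*),\qquad p=t_*+i\,\frac{\eta(t_*)}v,\qquad A(t)=iv(t-p).
\]
Thus $A$ is the uniform motion with $A(t_*)=\zeta(t_*)$. Since $w=e^{-2y}$ decreases with $y$,
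\begin{equation}\label{pole}
|v|\approx K|\eta(t_*)|,\qquad\Im p<0,\qquad|\Im p|\approx K^{-1}.
\end{equation}
If the branch does not cross, define $t_*=t_I$ and $v=\xi(t_I)/\tau$.

\begin{lemma}\label{pair}
Assume \mbox{\rm(H)}, and let $\zeta$ be a branch of a regular pair.

(i) If it crosses, then $|\zeta-A|\le C\Lam|v||t-p|^2\le|A|/2$ on $I^*$.

(ii) If it does not cross, then $|\zeta|\approx|v|\tau$ on $I$ and $\av\eta_I\ls|v|/K$.

(iii) Define $R$ by
\[
\frac{iv}\zeta=\frac1{t-p}+R\quad\text{in case (i)},\qquad\frac{iv}\zeta=R\quad\text{in case (ii)}.
\]
Then $\sup_I|R|\ls\tau^{-1}$, and for all $g\in H^1_0(I)$ and $p'\in\C\setminus\R$,
\begin{equation}\label{cauchyR}
\Big|\int_I\frac{gR}{t-p'}\,dt\Big|\ls\tau^{-1}\|g\|_I.
\end{equation}
\end{lemma}

\begin{proof}
Put $s=t-t_*$. For $1/K\le\si\le3\tau$ let
\[
J=J_\si=I^*\cap\{|s|\le\si\},\qquad l=\log(2+K\si),\qquad\delta(\si)=\frac l{K\si}+\Lam\si.
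\]
Note that $l/K\ls\si$ and $\int_{1/K}^{3\tau}\delta(\si)\,d\si/\si\ls1$. By (H) and Lemma \ref{bmo}(ii),
\begin{equation}\label{wosc}
|w_b-w_b(t_*)|+|w_c-w_c(t_*)|\ls\Lam l\qquad\text{on }J.
\end{equation}
In the first three steps the pair is close.

\medskip\noindent{\bf Step 1}. The equations. Let
\[
\mu(t)=-w_b(t_*)w_c(t_*)\big(|Z_b(t)|^2-|Z_c(t)|^2\big),
\]
so that $\mu(t_*)=w_b(t_*)-w_c(t_*)$. From \eqref{motion},
\[
\dot\mu=-2\frac{w_b(t_*)w_c(t_*)}{K^2}\Re(q\zeta),\qquad
\dot\xi=(w_b-w_c)(1-\Im\Psi_c)-\frac{w_b}{K^2}\Im(q\zeta).
\]
Using \eqref{wosc}, we can write this on $J$ as
\begin{equation}\label{system}
\dot\mu=q_1\xi+q_2\eta,\qquad\dot\xi=(1+\eps)\mu+K^{-1}\alpha_2q_2\xi,\qquad\eta=K^{-1}\alpha_1\mu.
\end{equation}
Here $q_1,q_2$ are $\Im q,\Re q$ multiplied by constants of modulus $\approx1$, and
\[
|\alpha_i|\ls1,\qquad|\dot\alpha_i|\ls L,\qquad|\eps|\ls\Lam l/K.
\]
The bounds on $\alpha_i$ hold because they are smooth functions of $y_b+\frac12\log K$ and $y_c+\frac12\log K$.

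Set $S=\av\mu_J+|\xi(t_*)|/\si$. Since $|\dot\xi|\ls|\mu|+L|\xi|$, $|\dot\eta|\ls L|\zeta|$ and $L\si$ is small,
\begin{equation}\label{size}
\sup_J|\zeta|\ls\si S,\qquad\av{\dot\xi}_J\ls S,\qquad\sup_J|\dot\eta|\ls L\si S.
\end{equation}
Let $F_i$ be the primitive of $q_i$ with mean zero on $J$. By (H) and Lemma \ref{bmo}(ii), $\av{F_i}_J\ls\Lam$ and $\sup_J|F_i|\ls\Lam l$. Integration by parts gives
\begin{equation}\label{mu}
\mu(t)=\mu(t_*)+\big[F_1\xi+F_2\eta\big]_{t_*}^t-\int_{t_*}^t(F_1\dot\xi+F_2\dot\eta).
\end{equation}
Each nonconstant term on the right has $\av\cdot_J\ls\Lam\si S$.

\medskip\noindent{\bf Step 2}. No crossing. Take $\si=3\tau$. By \eqref{mu} there is a constant $\mu_0$ with $\av{\mu-\mu_0}_{I^*}\ls\eps_0S$. Hence $S\ls|\mu_0|+|v|$ and
\[
\xi=v\tau+\mu_0s+O(\eps_0\tau S)\qquad\text{on }I^*.
\]
If $|\mu_0|\ge|v|$, then $\xi$ has opposite signs at $s=\pm3\tau/2$, which is excluded. So $|\mu_0|<|v|$. Together with \eqref{size}, this proves (ii) and also $\av{\dot\zeta}_I\ls|v|$.

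\medskip\noindent{\bf Step 3}. Crossing. Now $\xi(t_*)=0$ and $\mu(t_*)=v$. Formula \eqref{mu} gives $\av{\mu-v}_J\ls\Lam\si(S+|v|)$, so $S\ls|v|$. By \eqref{system} and \eqref{size},
\begin{equation}\label{first}
\av{\dot\zeta-\dot A}_J\ls\Lam\si|v|,\qquad\sup_J|\zeta-A|\ls\Lam\si^2|v|.
\end{equation}
The choice $\si=\max(|s|,1/K)\approx|t-p|$ proves (i).

We also need the leading part of $\zeta-A$. From \eqref{mu} we get $\sup_J|\mu-v|\ls\Lam l\si|v|$. Therefore each of
\[
\eta(t)-\eta(t_*),\qquad\int_{t_*}^t\eps\mu,\qquad K^{-1}\int_{t_*}^t\alpha_2q_2\xi
\]
is $O(\Lam l\si|v|/K)$ on $J$. For the last one, integrate by parts using $F_2$.

Next, in \eqref{mu} replace $\xi$ by $vs$ and $\dot\xi$ by $v$, and drop the terms containing $F_2$. By \eqref{size} and \eqref{first}, the error has $\av\cdot_J\ls\Lam\si|v|\delta(\si)$. What remains of $\mu-v$ is $v\int_0^sxq_1(t_*+x)\,dx$. Integrating the equation for $\xi$, we obtain on $J$
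\begin{equation}\label{second}
\zeta-A=ivE(s)+O\big(\Lam\si^2|v|\delta(\si)\big),\qquad E(s)=\int_0^s(s-x)\,x\,q_1(t_*+x)\,dx.
\end{equation}

\medskip\noindent{\bf Step 4}. Pairs which are not close. Here $|w_b-w_c|\approx K$. By \eqref{ell} and \eqref{wosc}, on $J$ we have
\[
|\dot\zeta-i(w_b-w_c)(t_*)|\ls\Lam l,\qquad|\eta-\eta(t_*)|\ls\Lam l/K.
\]
For a crossing branch this gives \eqref{first}, and \eqref{second} with $E=0$. For any other branch it gives the conclusions of Step 2, by the same sign argument.

\medskip\noindent{\bf Step 5}. Proof of (iii). Extend $g$ by zero. It satisfies
\begin{equation}\label{holder}
|g(t)-g(t')|\ls\|g\|_I\,(|t-t'|/\tau)^{1/2}.
\end{equation}
In particular the Cauchy integral of any $g\in H^1_0(I)$ is $O(\|g\|_I)$. Without crossing, Steps 2 and 4 give $\|R\|_I\ls\tau^{-1}$, and we apply this remark to $gR$.

Suppose that the branch crosses. Then $R=iv(A-\zeta)/(\zeta A)$. By \eqref{first}, $|R|\ls\Lam$ on $I^*$, and
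\begin{equation}\label{Rholder}
|R(t)-R(t')|\ls\Lam\Big(\frac{|t-t'|}{|t'-p|}\Big)^{1/2}\qquad\text{if }|t-t'|\le\tfrac12|t'-p|.
\end{equation}
By \eqref{second}, $R=-E(s)/s^2+O(\Lam\delta(|s|))$ for $|s|\ge1/K$. Let $f_1$ be a primitive of $q_1$. Then
\[
\frac{E(s)}{s^3}=\Phi'(s),\qquad\Phi(s)=\int_0^1(1-x)f_1(t_*+sx)\,dx,
\]
and (H) gives $|\Phi(\si)-\Phi(-\si)|\ls\Lam$. Consequently, for $1/K\le\si_1<\si_2$ with $[t_*-\si_2,t_*+\si_2]\subset I^*$,
\begin{equation}\label{pv}
\Big|\int_{\si_1<|s|<\si_2}\frac Rs\,dt\Big|\ls\Lam.
\end{equation}

Now let $t'=\Re p'$. If $t'\notin I$, then $g(t')=0$ and \eqref{holder} proves \eqref{cauchyR}. If $t'\in I$, integrate over $[t'-\tau,t'+\tau]\subset I^*$ and use \eqref{holder} to replace $g$ by $g(t')$. Since $|R|\ls\Lam$, it remains to show that
\[
\int_{|\Im p'|<|t-t'|<\tau}\frac R{t-t'}\,dt=O(\Lam).
\]
Put $d=|t'-p|$. The part $|t-t'|<d/2$ is $O(\Lam)$ by \eqref{Rholder}. The part $d/2<|t-t'|<Cd$ is $O(\Lam)$ by the bound on $R$. In the remaining part, moving the centre from $t'$ to $t_*$ and reducing the outer radius to $\tau/2$ costs $O(\Lam)$. Then \eqref{pv} applies. Since $\Lam\le\tau^{-1}$, the proof is complete.
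\end{proof}

\subsection{Summing the interactions}
Let $H\ge1$ be a function on $I^*$. For a branch $\zeta$ we write $H[\zeta]=H(t_*)$ if it crosses, and $H[\zeta]=1$ otherwise. The symbol $\sum_\zeta$ denotes the sum over all branches of a pair. It is zero for an exceptional pair. We also put $\bar w_c=(w_c)_I$.

\begin{lemma}\label{count}
Assume \mbox{\rm(H)}. For fixed $b\in\cA$ and $\Omega\in\R$,
\begin{align}
K^2\int_\cA\sum_\zeta\frac{H[\zeta]}{\tau v^2}\,dc&\ls L\,H_{I^*},\label{count1}\\
K^2\int_\cA\min\big(\tau,|\bar w_c-\Omega|^{-1}\big)\,dc&\ls L.\label{count2}
\end{align}
\end{lemma}
\begin{proof}
Give the set of all branches the measure $\int\sum_\zeta dc$. At a fixed time, the branches for which $\zeta$ lies in a set $Q\subset\C$ have measure $O(K^{-1}|Q|)$.

Consider the crossing branches with $(t_*,\eta(t_*))$ in a small rectangle $[t,t+\Delta t]\times[\eta,\eta+\Delta\eta]$, where $K\Delta t\le\Delta\eta\ll|\eta|$. By \eqref{crude}, at time $t$ they lie in a rectangle with sides $O(\Delta\eta)$ and $O(K|\eta|\Delta t)$. The distribution of $(t_*,\eta(t_*))$ is therefore bounded by $C|\eta|\,dt\,d\eta$. By \eqref{pole}, crossing branches contribute to \eqref{count1} at most
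\[
\frac C\tau\int_{I^*}H\,dt\int_{e^{-7L}}^{20}\frac{d\eta}\eta\ls L\,H_{I^*}.
\]

Consider next the non-crossing branches with $|v|\approx2^n$. By Lemma \ref{pair}(ii), each spends at least half of $I$ in the rectangle $|\xi|\ls2^n\tau$, $|\eta|\ls\min(1,2^n/K)$. By Fubini's theorem they contribute $O(\min(1,K2^{-n}))$. Only $2^n\gtrsim e^{-7L}$ occurs, so the sum over $n$ is $O(L)$. This proves \eqref{count1}.

Finally, let $|\bar w_c-\Omega|\le x$ with $x\ge\tau^{-1}$. By (H), $|w_c-\Omega|\ls x$ during half of $I$. Such labels have area $O(K^{-2}x)$. Summing over dyadic $x$ gives \eqref{count2}, since $|\cA|\ls K^{-1}$.
\end{proof}

The next lemma is where the sign of $\Im p$ is used.

\begin{lemma}\label{twopoles}
To each $g\in H^1(I)$ one can associate a function $H_g\ge1$, with $\av{H_g}_{I^*}\ls1$, such that the following holds. Let $\zeta_1,\zeta_2$ be branches of regular pairs, possibly for two different solutions satisfying \mbox{\rm(H)}. Then for $g\in H^1_0(I)$ and $h\in H^1(I)$,
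\[
\Big|\int_I\frac{gh}{\zeta_1\zeta_2}\,dt\Big|\ls\|g\|_I\|h\|_I\sum_{i=1,2}\frac{H_g[\zeta_i]\,H_h[\zeta_i]}{\tau v_i^2}.
\]
\end{lemma}
\begin{proof}
Extend each function in $H^1(I)$ continuously to $\R$, so that it is affine on the two outer thirds of $I^*$ and zero outside $I^*$. For $\Im p<0$ define
\[
Tg(p)=\int_\R\frac{g(t)}{(t-p)^2}\,dt=\int_\R\frac{\dot g(t)}{t-p}\,dt,\qquad g^*(t)=\sup_{x>0}|Tg(t-ix)|.
\]
Put $H_g=1+\tau Mg^*/\|g\|_I$, with $H_0=1$. The function $Tg$ is the Poisson integral of a linear combination of $\dot g$ and its Hilbert transform. The maximal theorem therefore gives $\|Mg^*\|_{L^2}\ls\|\dot g\|_{L^2}$, and so $\av{H_g}_{I^*}\ls1$.

Let $t_0=\Re p$. Since $\int_\R(t-p)^{-2}dt=0$,
\[
T(gh)(p)=g(t_0)Th(p)+h(t_0)Tg(p)+\int_\R\frac{(g-g(t_0))(h-h(t_0))}{(t-p)^2}\,dt.
\]
By Hardy's inequality the last term is $O(\|\dot g\|_{L^2}\|\dot h\|_{L^2})$. Hence
\begin{equation}\label{leibniz}
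M(gh)^*\ls\tau^{-1}\|g\|_I\|h\|_I\,H_gH_h.
\end{equation}

Now insert the decomposition of Lemma \ref{pair}(iii) for $\zeta_1$ and $\zeta_2$. Every term containing $R_1$ or $R_2$ contributes $O(\|g\|_I\|h\|_I/(\tau|v_1v_2|))$, which is acceptable. If both branches cross, there is one more term, namely $-(v_1v_2)^{-1}$ times
\[
\int_\R\frac{gh}{(t-p_1)(t-p_2)}\,dt=\int_0^1T(gh)\big(xp_1+(1-x)p_2\big)\,dx.
\]
This identity holds because, by \eqref{pole}, the segment $[p_1,p_2]$ lies in the lower half-plane. The right side is bounded by $M(gh)^*(\Re p_i)$ for either value of $i$. Choose $i$ with $|v_i|$ smallest and use \eqref{leibniz}.
\end{proof}

\subsection{Proofs of Proposition \ref{apriori} and Theorem \ref{distance}}

\begin{proof}[Proof of Proposition \ref{apriori}]
{\bf Step 1}. The induction. If $K\tau\le1$, both estimates follow from \eqref{loglip} and \eqref{dual}. Suppose that they hold for all admissible intervals, labels and values of $L$ with $K\tau\le2^n$. Let $1<K\tau\le2^{n+1}$.

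Let $J\subset I^*$ have length at most $e^{-20}\tau$. Then $5J\subset5I$, $7L|J|\le c_1$, and $w_c(t_J)|J|\le2^n$ for all $c\in\cA(K)$. The induction hypothesis thus applies on $J$, with $7L$ in place of $L$. By Lemma \ref{bmo}(i), (H) holds with $\Lam=C_0C_1L$ for an absolute constant $C_0$.

We show below that, if $\Lam\tau\le\eps_0$, the left sides of \eqref{ap1} and \eqref{ap2} are $O(L)$ with a constant independent of $C_1$. We can then fix $C_1$ large, and afterwards take $c_1\le\eps_0/(C_0C_1)$, to close the induction.

Call $c$ \emph{near} if $|y_c(t_I)-y_a(t_I)|\le3$, and \emph{far} otherwise. Let $g\in H^1_0(I)$ with $\|g\|_I\le1$.

\medskip\noindent{\bf Step 2}. Proof of \eqref{ap2}. Choose the branch of $\lam_b$ so that $\zeta=\lam_a-\lam_b$. Put $\zeta^x=x\lam_a+(1-x)\lam_b-\lam_c$. By \eqref{Psi}, we must integrate against $d|m|(c)$ the quantity
\begin{equation}\label{target}
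K^2\Big|\int_Ig\,\frac{k(\zeta^1)-k(\zeta^0)}{\zeta^1-\zeta^0}\,dt\Big|.
\end{equation}

For far $c$, the quotient is $\int_0^1k'(\zeta^x)\,dx$. Apply Lemma \ref{phase}(i) with $\ell=L+\ell_c$ and $\Omega=xw_a+(1-x)w_b-w_c$. Here $|\Omega|\approx\max(K,w_c)$, so \eqref{target} is at most
\begin{equation}\label{far}
C\int_I\big(|\dot g|+(L+\ell_c)|g|\big)\min\big(|Z_c|^{-2},K^{3/2}|Z_c|\big)\,dt.
\end{equation}
At each time the integral of the minimum against $|m|$ is $O(L)$. With the additional factor $\ell_c$ it is $O(L^2)$. The far labels therefore contribute $O(L+\tau L^2)=O(L)$.

Near labels which form an exceptional pair with $a$ or $b$ contribute $O(1)$, by \eqref{exc} and $|\zeta|\ge e^{-L}$.

For the other near labels use \eqref{partial}. The sum over branches contributes $O(L)$, by Lemma \ref{twopoles} with $h=1$ and by \eqref{count1} for $a$ and for $b$. The exponential terms give $\int_0^1e^{\zeta^x}dx$. By (H) and \eqref{ell}, Lemma \ref{phase}(ii) applies to $\zeta^x$ with $\Omega=x\bar w_a+(1-x)\bar w_b-\bar w_c$. Then \eqref{count2} gives $O(L)$ again.

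\medskip\noindent{\bf Step 3}. Proof of \eqref{ap1}. We have
\[
\dot w_a=-\frac{w_a^2}\pi\int\Im k(\lam_a-\lam_c)\,dm(c).
\]
Since $\|w_a^2/K^2\|_I\ls1$, we may absorb this factor into $g$ and replace $w_a^2$ by $K^2$. Far and exceptional labels are treated as in Step 2.

For the remaining labels, fix a smooth even cutoff $\chi$, supported in $(-1,1)$ and equal to $1$ near $0$. Write
\[
\Im k(\zeta)=\sum_{n\in\Z}\kappa_0(\zeta+2\pi in)+\kappa(\zeta),\qquad\kappa_0(\zeta)=\chi(\xi)\Im\frac1\zeta.
\]
The function $\kappa$ is smooth, periodic and odd in $\xi$. It contributes $O(L)$ by Lemma \ref{phase}(ii) and \eqref{count2}.

For bounded $\eta$ we have $|\kappa_0|+|\nabla\kappa_0|\ls|\zeta|^{-2}$. A non-crossing branch thus gives $|\int g\kappa_0(\zeta)|\ls1/(\tau v^2)$. For a crossing branch, Lemma \ref{pair}(i) gives $|\kappa_0(\zeta)-\kappa_0(A)|\ls\Lam/|v|$, and both terms vanish unless $|t-t_*|\ls1/|v|$. Moreover $\kappa_0(A)$ is odd in $t-t_*$, so
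\[
\Big|\int_\R g\,\kappa_0(A)\,dt\Big|=\Big|\int_\R(g-g(t_*))\,\kappa_0(A)\,dt\Big|\ls\frac{M\dot g(t_*)}{v^2}.
\]
In all cases $|\int g\kappa_0(\zeta)|\ls H[\zeta]/(\tau v^2)$ with $H=1+\tau M\dot g$. Since $H_{I^*}\ls1$, estimate \eqref{count1} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distance}]
Take $\cT$ containing $[0,T']$ in its interior. For small $r$, the bound $|\dot y_a|\ls|y_a|$ gives $e^{-L}\le|Z_a|\le r_0$ on $\cT$, with $L=C\log(1/r)$. Cover $[0,T']$ by $O(L)$ intervals of length $c_1/L$, consecutive ones overlapping by half. By \eqref{ap1}, the means of $w_a$ on consecutive intervals differ by $O(L)$. By Lemma \ref{bmo}(ii), $w_a$ differs from its mean on each interval by $O(L^2)$. Hence $|w_a(t)-w_a(0)|\ls L^2$.
\end{proof}

\section{Weighted estimates for the difference of two solutions}

Consider two Lagrangian solutions with the same data, extended in the same way to negative times. Quantities belonging to the second carry a tilde. Let $r_0$ be admissible for both on a neighbourhood of $t=0$, and put
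\[
\cN_j=\{a:\ 0<|a-z_j(0)|<r_0\}.
\]
All other labels, including the vortices, are called \emph{outer}. When working near $z_j$ we write $r_c=|c-z_j(0)|$.

By Theorem \ref{distance} and \eqref{ell}, we can restrict time to a small interval around $0$ on which both solutions have two further properties. First,
\begin{equation}\label{radii}
|y_a-\log r_a|\le1/100\qquad\text{for }0<r_a\le r_0.
\end{equation}
Second, outer labels move by less than $r_0/1000$.

Define $D$, $P$ and a finite measure $\nu$ on the labels by
\[
\begin{array}{llll}
D_a=\lam_a-\tilde\lam_a,&P_a=r_a^{-4}\big(|Z_a|^2-|\tilde Z_a|^2\big),&d\nu=r_a^{-1}da&\text{on }\cN_j,\\[3pt]
D_a=X_a-\tilde X_a,&P_a=0,&d\nu=d|m|&\text{for outer }a.
\end{array}
\]
The branches are chosen so that $D=0$ for $t\le0$. We write $\|\cdot\|_\nu$ for the norm of $L^2(\nu)$, and $D_{z_k}=z_k-\tilde z_k$.

On $\cN_j$ put $G_a=r_a^{-2}(\Psi_a-\tilde\Psi_a)$. Then \eqref{motion} gives
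\begin{equation}\label{diffeq}
|\dot D_a|\ls|P_a|+|G_a|,\qquad\dot P_a=2r_a^{-2}\Re G_a.
\end{equation}
By Theorem \ref{distance} and \eqref{loglip}, each of $P_a,G_a,\dot D_a,D_a$ is $O(\log^2r_a)$. Hence, for every large $L$,
\begin{equation}\label{core}
\Big\|\mathbf 1_{\{a\in\cN_j,\ r_a<e^{-L}\}}\sup_t\big(|P_a|+|G_a|+|\dot D_a|+|D_a|\big)\Big\|_\nu\ls e^{-L/3}.
\end{equation}

For every label $c\neq z_j(0)$, let $D_c^j=\lam_c-\tilde\lam_c$ be computed in the coordinates centred at $z_j$. Then $D^j=D$ on $\cN_j$, and
\begin{equation}\label{Dj}
|D_c^j|\ls|D_c|+\sum_k|D_{z_k}|\qquad\text{for }c\notin\cN_j.
\end{equation}
Given $a\in\cN_j$, we now call $c$ \emph{near} if $|\log(r_c/r_a)|\le3$, and \emph{far} otherwise.

\subsection{The estimate at a fixed time}

\begin{proposition}\label{fixed}
For all large $L$, at each time,
\[
\|G\|_{L^2(\cN_j,\nu)}\ls L\|D\|_\nu+e^{-L/3},\qquad\|\dot D\|_\nu\ls\|P\|_\nu+L\|D\|_\nu+e^{-L/3}.
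\]
\end{proposition}
\begin{proof}
By \eqref{core}, for the first estimate we only need to consider $r_a\ge e^{-L}$. Since $k(\lam_a-\lam_c)=Z_a^2/(Z_c(Z_a-Z_c))$, the integrand defining $G_a$ is bounded by
\begin{equation}\label{integrand}
C\big(|D_a|+|D_c^j|\big)\frac{\max(1,r_a/r_c)}{|Z_a-Z_c|\,|\tilde Z_a-\tilde Z_c|}.
\end{equation}

For far $c$ the fraction is $\approx(r_c\max(r_a,r_c))^{-1}$. Its integral against $|m|$ is $O(L)$, which handles $D_a$. The term $D_c^j$ is handled by Lemma \ref{weight} for $c\in\cN_j$, and by \eqref{Dj} for the other far labels.

The near labels for which one of the two distances in \eqref{integrand} is below $e^{-L}r_a$ have area $O(e^{-2L}r_a^2)$. Estimating the two solutions separately, we see that they contribute $O(e^{-L})$ to $G_a$. On the remaining near pairs, the fraction has integral $O(L)$ in $c$, and also in $a$, by the Cauchy--Schwarz inequality and area preservation. Since $r_a\approx r_c$, Schur's test completes the first estimate.

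With \eqref{diffeq}, this proves the second estimate on each $\cN_j$. For a vortex,
\[
|\dot D_{z_j}|\ls\int r_c^{-1}|D_c^j|\,d|m|(c)\ls\|D\|_\nu.
\]
For an outer fluid particle $a$, the vortices contribute $O(|D_a|+\sum_k|D_{z_k}|)$ to $\dot D_a$. The contribution of the fluid has an integrand bounded by
\[
C\,\frac{|X_a-\tilde X_a|+|X_c-\tilde X_c|}{|X_a-X_c|\,|\tilde X_a-\tilde X_c|}\,|\om_0(c)|.
\]
Remove the pairs at distance below $e^{-L}$ in either solution, and apply Schur's test as before. Since $|X_c-\tilde X_c|\ls|D_c|+\sum_k|D_{z_k}|$, this gives the required bound.
\end{proof}

\subsection{The estimate averaged in time}
The second equation of \eqref{diffeq} contains the unbounded factor $r_a^{-2}$. It disappears after averaging.

\begin{proposition}\label{averaged}
There is $c_2>0$ such that, for all large $L$ and all intervals $I$ with $\tau L\le c_2$,
\[
\big\|[\dot P]_I\big\|_\nu\ls L\,\big\|\,\|D\|_I\big\|_\nu+e^{-L/3}.
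\]
\end{proposition}
\begin{proof}
Labels with $r_a<e^{-L}$ are covered by \eqref{core}. If $r_a^{-2}\tau\le1$, then $[\dot P_a]_I\ls\av{G_a}_I$ and Proposition \ref{fixed} applies. It remains to treat $a\in\cN_j$ with
\[
\tau^{-1}\le K:=r_a^{-2}\le e^{2L}.
\]

For small $c_2$, apply Proposition \ref{apriori} with $7L$ in place of $L$. It shows that both solutions satisfy (H), with $\Lam=CL$, on every set $\cA(K')$ with $\tau^{-1}\le K'\le e^{3L}$. Choose real $g_a\in H^1_0(I)$ with $\|g_a\|_I\le1$ and $[\dot P_a]_I\ls|\int g_a\dot P_a|$. One may take $\dot g_a$ proportional to $P_a-(P_a)_I$. With $\zeta=\lam_a-\lam_c$ and $\tilde\zeta=\tilde\lam_a-\tilde\lam_c$, we have $\zeta-\tilde\zeta=D_a-D_c^j$ and
\begin{equation}\label{Pdot}
[\dot P_a]_I\ls K^2\int\Big|\int_Ig_a\big(k(\zeta)-k(\tilde\zeta)\big)dt\Big|\,d|m|(c).
\end{equation}
Abbreviate $d_a=\|D_a\|_I$.

\medskip\noindent{\bf Step 1}. Near labels. These belong to $\cN_j$. Those which form an exceptional pair with $a$ in either solution contribute $O(e^{-2L})$, by \eqref{exc}. For the others we use \eqref{partial}.

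The exponential terms equal $e^\zeta(1-e^{D_c-D_a})$. By \eqref{radii}, $\Re(D_c-D_a)$ is bounded, so $\|1-e^{D_c-D_a}\|_I\ls d_a+d_c$. By Lemma \ref{phase}(ii), their contribution to \eqref{Pdot} is at most
\[
CK^2\int_{\rm near}(d_a+d_c)\min\big(\tau,|\bar w_a-\bar w_c|^{-1}\big)\,dc.
\]
By \eqref{count2} and Schur's test, this has $L^2(\nu)$ norm $O(L\|d\|_\nu)$.

For the sum in \eqref{partial}, apply Lemma \ref{twopoles} with $h=D_a$ and with $h=D_c$. Put $H_a=H_{g_a}+H_{D_a}$ and $H_c'=H_{D_c}$. The contribution is at most
\begin{equation}\label{mainterm}
CK^2\int_{\rm near}\sum_\zeta\frac{d_aH_a[\zeta]^2+d_cH_a[\zeta]H_c'[\zeta]}{\tau v^2}\,dc,
\end{equation}
plus the same expression for the second solution. By \eqref{count1} applied to $H_a^2$, the first part of \eqref{mainterm} is $O(Ld_a)$. By the Cauchy--Schwarz inequality and the same bound, the square of the second part is at most
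\[
CLK^2\int_{\rm near}\sum_\zeta\frac{d_c^2\,H_c'[\zeta]^2}{\tau v^2}\,dc.
\]
Integrate this against $r_a^{-1}da$ and exchange the integrals. We have $r_a\approx r_c$, and $t_*$ and $|v|$ do not change when $a$ and $c$ are interchanged. So \eqref{count1} applies with $c$ fixed, on $\cA(\max(r_c^{-2},\tau^{-1}))$. The result is $O(L^2\|d\|_\nu^2)$.

\medskip\noindent{\bf Step 2}. Far labels. Write
\[
k(\zeta)-k(\tilde\zeta)=(D_a-D_c^j)\int_0^1k'\big(x\zeta+(1-x)\tilde\zeta\big)\,dx.
\]
Apply Lemma \ref{phase}(i) with $g=g_a(D_a-D_c^j)$ and $\Omega=x(w_a-w_c)+(1-x)(\tilde w_a-\tilde w_c)$. Since $|\Omega|\approx\max(K,r_c^{-2})$ and $\tilde\ell_c\approx\ell_c$, the contribution of $c$ is bounded by \eqref{far}.

If $c\in\cN_j$, then $\tau\ell_c\ls1+\log^+(r_a/r_c)$. Thus \eqref{far} is at most
\[
C(d_a+d_c)\Big(1+\log^+\frac{r_a}{r_c}\Big)\min\big(r_c^{-2},r_cr_a^{-3}\big)\ls\frac{d_a+d_c}{r_c\max(r_a,r_c)}.
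\]
The term $d_a$ integrates to $O(Ld_a)$, and Lemma \ref{weight} handles $d_c$.

If $c$ is outer, then \eqref{far} is $O(d_a+d_c+\sum_kd_{z_k})$.

Finally let $c\in\cN_k$ with $k\neq j$, and put $\rho=|c-z_k(0)|$. Then $\ell_c+|\dot X_c|+|\dot{\tilde X}_c|\ls\rho^{-1}$. Differentiating $X_c-\tilde X_c$ in the coordinates centred at $z_k$ gives
\[
|\dot D_c^j|\ls|\dot D_c|+\sum_i|\dot D_{z_i}|+\rho^{-1}\Big(|D_c|+\sum_i|D_{z_i}|\Big).
\]
Together with \eqref{Dj}, this bounds \eqref{far} by $C\rho^{-1}(d_a+d_c+\sum_id_{z_i})$. Since $\rho^{-1}d|m|\ls d\nu$ on $\cN_k$, all labels outside $\cN_j$ together contribute $O(d_a+\|d\|_\nu)$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $L$ be large and $\tau=c/L$, where $c\le c_2$ is a small constant. Put
\[
I_n=\Big[\frac{(n-2)\tau}2,\frac{n\tau}2\Big],\qquad E_n=\big\|\av D_{I_n}\big\|_\nu+\tau\big\|\av P_{I_n}\big\|_\nu.
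\]
Then $E_0=0$, and each $E_n$ is finite by \eqref{core}. Consecutive intervals overlap by half, so for every label
\[
\av{P_a}_{I_n}\ls\av{P_a}_{I_{n-1}}+[\dot P_a]_{I_n},\qquad\av{D_a}_{I_n}\ls\av{D_a}_{I_{n-1}}+\tau\av{\dot D_a}_{I_n}.
\]
Proposition \ref{fixed} gives $\big\|\,\|D\|_{I_n}\big\|_\nu\ls E_n+e^{-L/3}$. Propositions \ref{averaged} and \ref{fixed} then yield, in turn,
\begin{align*}
\tau\big\|\av P_{I_n}\big\|_\nu&\ls E_{n-1}+\tau LE_n+e^{-L/3},\\
\big\|\av D_{I_n}\big\|_\nu&\ls E_{n-1}+\tau\big\|\av P_{I_n}\big\|_\nu+\tau LE_n+e^{-L/3}.
\end{align*}
The constants do not depend on $c=\tau L$. Fix $c$ so small that $\tau LE_n$ can be absorbed. We obtain $E_n\le C(E_{n-1}+e^{-L/3})$, and therefore
\[
E_n\le(2C)^ne^{-L/3}.
\]

Choose $T_1>0$ small, with $(2T_1/c)\log(2C)\le1/6$. Then $E_n\le e^{-L/6}$ whenever $n\tau/2\le T_1$. Since $T_1$ is independent of $L$, letting $L\to\infty$ gives $D=0$ almost everywhere for $dt\,d\nu$ on $[0,T_1]$. Hence $\om=\tilde\om$ and $z_j=\tilde z_j$ on this interval. The velocities then coincide, and so do their flows.

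The argument can be restarted at any time up to which the solutions agree. By continuity, they agree on $[0,T)$. The last assertion of the theorem follows from the global existence result of \cite{MP}. \qed

\section{Application to distributional solutions}

A \emph{distributional solution} on $[0,T)$ consists of $\om\in L^\infty_{\rm loc}([0,T);L^1\cap L^\infty)$ and continuous curves $z_j$, distinct at each time. They must satisfy $\partial_t\om+\operatorname{div}(u\om)=0$, $\om(0)=\om_0$ in the sense of distributions, and the equations for $z_j$ in integrated form. For one vortex, Lacave and Miot \cite{LM} proved that such solutions are Lagrangian. We recall the argument for any $N$.

\begin{proposition}
Every distributional solution is Lagrangian. Consequently, for given data there is at most one distributional solution on $[0,T)$.
\end{proposition}
\begin{proof}
Away from the vortices, $u$ is divergence free, locally log-Lipschitz and locally in $L^\infty_tW^{1,p}_x$ for all $p<\infty$. The bound $|\dot y|\ls|y|$ of Section 2 shows that no trajectory reaches a vortex, forwards or backwards in time. So $u$ has an area-preserving flow $X$.

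The function $f=\om-\om_0\circ X^{-1}$ solves the transport equation away from the vortices, with zero initial value. By the renormalization theorem of DiPerna and Lions \cite{DL}, so does $|f|$.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Test the equation for $|f|$ with
\[
\big(1-\chi(\eps|x|)\big)\prod_j\chi\big(|x-z_j(t)|/\eps\big).
\]
The field $B(x-z_j)$ is tangent to the level sets of the $j$-th factor, and the rest of the velocity relative to $z_j$ is bounded there. That factor therefore produces an error $O(\eps\|f\|_{L^\infty})$. The cutoff at infinity produces $O(\eps\|f\|_{L^\infty_tL^1_x})$. Letting $\eps\to0$ gives $f=0$.

Thus $\om$ is transported by $X$. It follows that $B*\om$ is continuous in time and that the trajectories are $C^1$. Uniqueness now follows from Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{LM} C. Lacave, E. Miot, Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex, \emph{SIAM J. Math. Anal.} 41 (2009).
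\end{thebibliography}

\end{document}
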